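\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,latexsym}

\title{Absolutely continuous spectrum \\ on disordered topological surfaces \\ with half a flux quantum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\SM}{{\mathbb S}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Ker}{\mathop{\rm Ker}}
\newcommand{\Ran}{\mathop{\rm Ran}}
\newcommand{\IM}{\mathop{\rm Im}}
\newcommand{\HH}{{\bf H}}
\newcommand{\HF}{{\sf H}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\Uh}{\widehat{U}}
\newcommand{\xh}{\hat{x}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
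\newcommand{\qed}{\hfill$\Box$\vspace{.2cm}}

\begin{document}

\maketitle

\begin{abstract}
The Dirac operator in the plane with half a magnetic flux quantum through one point has absolutely continuous spectrum filling the real line for every bounded electric potential. For a class of stationary random potentials of arbitrary strength, its spectrum is almost surely purely absolutely continuous. The same mechanism acts on the disordered surface of a three-dimensional time-reversal invariant insulator. After a compact magnetic perturbation describing one vortex, the multiplicity of the absolutely continuous spectrum in the bulk gap is either infinite or has the parity of the strong $\ZM_2$-index. For random films of a strong topological insulator with slowly growing thickness and a half flux, the spectrum in the gap is purely absolutely continuous.

\vspace{.1cm}

\noindent MSCN: 47B80, 47A53, 81Q10, 82B44
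\end{abstract}

\section{Introduction and short overview}

The boundary states of a topological insulator are expected to remain extended in the presence of disorder. For a periodic half-plane model, the signature of the $J$-unitary transfer operator counts the edge modes, weighted by their direction \cite{SB,SV}. Under disorder, the corresponding statement is the existence of absolutely continuous spectrum. For one-dimensional boundaries this is well understood. It was proved for quantum Hall edges in \cite{FGW,BW}, for time-reversal invariant wires with an odd number of channels in \cite{SS}, and for quantum spin Hall edges in \cite{BC}. All these results rest on a net number, or a parity, of channels crossing a finite section of the boundary.

The surface of a three-dimensional strong topological insulator \cite{FKM} is two-dimensional and has no preferred direction, so there is no such channel count. Numerical work indicates that it is not localized at any disorder strength \cite{BTBB,NKR}. The delocalization theorems for higher-dimensional boundaries in \cite{PS} (see also the review \cite{SB3}) concern the complex symmetry classes. They exclude the Aizenman-Molchanov bound, but they do not produce continuous spectrum. This paper shows that half a flux quantum through a single point forces absolutely continuous spectrum on such a surface, whatever the time-reversal invariant disorder is.

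\vspace{.2cm}

The first main topic is the standard continuum model of the surface,
$$
\sigma\cdot\bigl(-\imath\nabla-\tfrac{1}{2}\nabla\theta\bigr)\;+\;V
\qquad\mbox{on }\;L^2(\RM^2,\CM^2)\;,
$$
where $\theta$ is the polar angle. The magnetic field vanishes away from the origin. For {\em every} bounded real $V$, each self-adjoint realization contains the momentum operator on $L^2(\RM)$ as a direct summand (Theorem~\ref{theo-Dirac}). If $V$ is a random potential of the multi-scale alloy type \eqref{eq-alloy}, the spectrum is almost surely {\em purely} absolutely continuous (Theorem~\ref{theo-DiracRandom}). This holds at all energies and for any strength of the disorder, which covers the whole plane and does not decay.

\vspace{.2cm}

The second main topic is the surface of a lattice insulator $H$ with a gap $\Delta$ and strong index $\nu(H)\in\{0,1\}$. No periodicity is assumed, and the disorder near the surface is arbitrary apart from being bounded and time-reversal invariant. Let a flux $\pi$ enter the half-space at one point and fan out into the bulk. This changes the hopping amplitudes only by $O(|x|^{-1})$. Theorem~\ref{theo-vortex} states that the multiplicity $m(E)$ of the absolutely continuous spectrum then satisfies
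$$
m(E)=\infty\qquad\mbox{or}\qquad m(E)\;=\;\nu(H)\mod 2
$$
for almost every $E\in\Delta$. This is a counterpart, for disordered two-dimensional surfaces, of the counting of edge modes by the signature. For $\nu(H)=1$, absolutely continuous spectrum fills the gap, and it is carried by states that stay at the surface (Corollary~\ref{coro-escape}). Theorem~\ref{theo-film} gives purely absolutely continuous spectrum for Anderson-type films whose thickness grows like an arbitrarily small power of the distance to the flux.

\vspace{.2cm}

The mechanism is as follows. A half flux changes the time-reversal operator by a phase which winds once around the flux. With respect to this new symmetry, a natural unitary built from the surface Hamiltonian is symmetric up to a trace class error, and a $\ZM_2$-index prevents the removal of this error. The best symmetric approximation then contains a unilateral shift together with its adjoint. Such a pair, which has index zero and a disc full of eigenvalues, is the model behind the example in Section~6.4 of \cite{SB}. Here the symmetry forces its appearance.

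Several ingredients have precedents. The perfectly conducting channel of wires with an odd number of channels goes back to \cite{AS}. Its creation by a half flux in a topological insulator is discussed physically in \cite{OGM,RGF}, and flux insertion is related to $\ZM_2$-indices in \cite{DS}. The use of a Wold decomposition to obtain absolutely continuous spectrum is due to \cite{ABJ,BW}, and Section~\ref{sec-odd} is a variant of its time-reversal invariant form in \cite{BC}. Proposition~\ref{prop-BBC} is an explicit instance of the bulk-boundary correspondence, known in $K$-theoretic form from \cite{Kub,BKR}. The proof of Theorem~\ref{theo-film} adapts an argument of \cite{JL}. The spectral results for two-dimensional surfaces listed above appear to be new.

The limits of the results should also be stated. The flux is essential to the method, and nothing is claimed about the spectral type without it. In particular, the operators are not translation covariant, even when the potential is stationary. The multiplicity itself is not determined, and the bulk is required to have a spectral gap, not just a mobility gap.

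\vspace{.2cm}

Section~\ref{sec-odd} contains the operator theory. Section~\ref{sec-Dirac} treats the Dirac operator and Section~\ref{sec-lattice} the lattice models; these two sections are independent of each other. Section~\ref{sec-example} gives an example. The standard facts (A1)--(A6) quoted in the proofs are stated in the appendix.

\vspace{.2cm}

\noindent {\bf Notations:} Hilbert spaces are complex and separable, with scalar product $\phi^*\psi$. The symbol $\cong$ means unitary equivalence, and $A\equiv B$ means that $A-B$ is compact. The bilateral shift is $S$, and $\Lambda_I$ is multiplication by the variable on $L^2(I)$. The Pauli matrices are $\sigma_j$. Indicator functions and the associated projections are written $\chi_B$.

\section{Odd symmetric operators and the shift}
\label{sec-odd}

Let $\Theta$ be an antiunitary operator with $\Theta^2=-\one$, and set $T^\tau=\Theta T^*\Theta^{-1}$. The map $\tau$ is linear, reverses products and commutes with the adjoint. As in \cite{SB2}, a bounded operator $T$ is called {\em odd symmetric} if $T^\tau=T$. Every bounded Borel function of a self-adjoint operator commuting with $\Theta$ is odd symmetric.

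The bilinear form $\beta(\phi,\psi)=(\Theta\phi)^*\psi$ is antisymmetric, and an odd symmetric $T$ satisfies $\beta(T\phi,\psi)=\beta(\phi,T\psi)$. Hence $\beta(T^m\phi,T^n\phi)$ is both symmetric and antisymmetric in $m,n$, so that
\begin{equation}
\label{eq-Kramers}
(\Theta T^m\phi)^*\,T^n\phi\;=\;0
\end{equation}
for all $m,n\geq 0$. If $T$ is invertible, this holds for all $m,n\in\ZM$.

\begin{lemma}
\label{lem-Kramers}
An odd symmetric unitary $U$ satisfies $U\cong R\oplus R$ for some unitary $R$.
\end{lemma}

\Proof By \eqref{eq-Kramers}, the cyclic subspaces of $\phi$ and $\Theta\phi$ are orthogonal. These two vectors have the same spectral measure. The orthogonal complement of the two subspaces reduces $U$ and is $\Theta$-invariant, so the space can be exhausted by such pairs.
\qed

\begin{proposi}
\label{prop-Wold}
Let $Z$ be an odd symmetric partial isometry with $k=\dim\Ker Z<\infty$.

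\vspace{.1cm}

\noindent {\rm (i)} There is an odd symmetric partial isometry which agrees with $Z$ on $(\Ker Z)^\perp$ and whose kernel has dimension $k$ {\rm mod} $2$. For even $k$ it is unitary.

\vspace{.1cm}

\noindent {\rm (ii)} Let $k=1$ and let $e$ be a unit vector in $\Ker Z$. Let $\Ee_+$ be the closed span of the $Z^n\Theta e$, $n\geq 0$, and set $\Ee_-=\Theta\Ee_+$. These two spaces are orthogonal and reduce $Z$. On $\Ee_+$ the operator $Z$ is the unilateral shift, on $\Ee_-$ it is the adjoint of that shift, and on $\Ee_0=(\Ee_+\oplus\Ee_-)^\perp$ it is an odd symmetric unitary. For each $\gamma\in\RM$,
$$
Z\,+\,e^{\imath\gamma}(\Theta e)e^*\;\cong\;S\oplus R\oplus R\;,
$$
where $S$ acts on $\Ee_+\oplus\Ee_-$ and $R\oplus R$ on $\Ee_0$.
\end{proposi}

\Proof (i) One has $\Ker Z^*=\Theta\Ker Z$. For orthonormal $e_1,e_2\in\Ker Z$, the operator $(\Theta e_2)e_1^*-(\Theta e_1)e_2^*$ is odd symmetric. Adding it to $Z$ gives a partial isometry and lowers $k$ by $2$.

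(ii) Set $f_n=Z^n\Theta e$. By \eqref{eq-Kramers}, $f_n\perp\Theta f_m$ for all $n,m\geq 0$. Thus $\Ee_+\perp\Ee_-$, and in particular $f_n\perp e$. Hence $Z^*f_{n+1}=Z^*Zf_n=f_n$, while $Z^*f_0=0$. It follows that the $f_n$ are orthonormal, that $\Ee_+$ reduces $Z$, and that $Z$ is the unilateral shift there. Conjugation by $\Theta$ gives the claim for $\Ee_-$. The space $\Ee_0$ is $\Theta$-invariant and orthogonal to the kernels of $Z$ and $Z^*$, so Lemma~\ref{lem-Kramers} applies to it. The rank one term joins the two unilateral shifts into a bilateral one.
\qed

\begin{coro}
\label{coro-trace}
Let $T$ be odd symmetric with $T^*T-\one$ of trace class, and let $\nu\in\{0,1\}$ be the parity of $\dim\Ker T$. Then $T$ is a trace class perturbation of a unitary equivalent to $S^{\oplus\nu}\oplus R\oplus R$, for some unitary $R$.
\end{coro}

\Proof Let $T=Z|T|$ be the polar decomposition. Then $T-Z$ is of trace class, and $\Ker Z=\Ker T$ is finite dimensional. As $|T|^\tau=|T^*|$, one has $T=T^\tau=|T^*|Z^\tau$. Uniqueness of the polar decomposition gives $Z^\tau=Z$. Now apply Proposition~\ref{prop-Wold} and Lemma~\ref{lem-Kramers}.
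\qed

\section{The Dirac operator with half a flux quantum}
\label{sec-Dirac}

\subsection{Arbitrary potentials}

Let $D=\sum_{j=1}^2\sigma_j(-\imath\partial_j-\frac{1}{2}\partial_j\theta)$. For a bounded measurable $V:\RM^2\to\RM$, let $A_V$ be the closure of $D+V$ on $C_c^\infty(\RM^2\setminus\{0\},\CM^2)$.

Separation of variables writes $A_0$ as the direct sum, over $\kappa\in\ZM$, of the radial operators $-\imath\sigma_2\partial_r+\kappa r^{-1}\sigma_1$. Such an operator is essentially self-adjoint if and only if $|\kappa|\geq\frac12$. Only $\kappa=0$ is exceptional, and $A_0$ has deficiency indices $(1,1)$; see \cite{Ger}. A bounded perturbation does not change these indices. Thus the self-adjoint extensions of $A_V$ form a circle.

Define
$$
(\Theta\psi)(x)\;=\;e^{\imath\theta(x)}\,\imath\sigma_2\,\overline{\psi(x)}\;.
$$
Then $\Theta^2=-\one$. The operation $\psi\mapsto\imath\sigma_2\overline{\psi}$ reverses the vector potential $\frac12\nabla\theta$, and the gauge transformation $e^{\imath\theta}$ restores it. Hence $\Theta$ commutes with $A_V$.

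\begin{theo}
\label{theo-Dirac}
For every bounded real $V$, every self-adjoint extension of $A_V$ is unitarily equivalent to $\Lambda_\RM\oplus K\oplus K$ for some self-adjoint $K$. In particular, its absolutely continuous spectrum is $\RM$.
\end{theo}

\Proof Let $Z_V$ be equal to $(A_V-\imath)(A_V+\imath)^{-1}$ on $\Ran(A_V+\imath)$ and to $0$ on the orthogonal complement. This is a partial isometry with one-dimensional kernel, spanned by a unit vector $e$, and $\Theta Z_V\Theta^{-1}=Z_V^*$. By von Neumann's theory, the Cayley transforms of the self-adjoint extensions are the unitaries $Z_V+e^{\imath\gamma}(\Theta e)e^*$. The claim follows from Proposition~\ref{prop-Wold}(ii).
\qed

\subsection{Random potentials}

A dyadic square is a set $q=2^{-k}(n+(0,1)^2)$ with $k\geq 0$ and $n\in\ZM^2$. Let $\lambda>0$ be arbitrary. Let the $\omega_q$ be independent real random variables with absolutely continuous distributions and $|\omega_q|\leq\lambda|q|$, where $|q|$ is the area. For a fixed bounded real $V_0$, set
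\begin{equation}
\label{eq-alloy}
V_\omega\;=\;V_0\,+\,\sum_q\omega_q\,\chi_q\;.
\end{equation}
This potential is bounded. If $V_0=0$ and the $\omega_q/|q|$ are identically distributed, then its restrictions to the unit squares are independent and identically distributed.

\begin{theo}
\label{theo-DiracRandom}
Almost surely, every self-adjoint extension of $A_{V_\omega}$ has purely absolutely continuous spectrum, equal to $\RM$.
\end{theo}

None of these extensions commutes with $\Theta$. To recover the symmetry, let us attach a second, clean copy of the plane. By Proposition~\ref{prop-Wold}(i), $Z_0\oplus Z_0$ has an odd symmetric unitary completion. Hence $A_0\oplus A_0$ has a self-adjoint extension $\HH_0$ commuting with $\Theta$. Set $\HH_V=\HH_0+(V\oplus 0)$.

Fix a dyadic square $B$ in the first plane whose closure does not contain the origin. On $L^2(B,\CM^2)$ define
$$
M(z)\;=\;\chi_B(\HH_V-z)^{-1}\chi_B\;,\qquad\IM z>0\;.
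$$

\begin{lemma}
\label{lem-M}
For almost every $E\in\RM$, the norm limit $M=M(E+\imath 0)$ exists and is compact. It satisfies $\Theta M\Theta^{-1}=M^*$, $\;\IM M\geq 0$ and $\IM M\neq 0$.
\end{lemma}

\Proof If $\psi$ is in the domain of $\HH_V^2$, then $\psi$ and $\HH_V\psi$ are locally in $W^{1,2}$ away from the origin. Thus $D\psi$ is locally in $L^4$ there, so $\psi$ is locally in $W^{1,4}$ and is bounded on $B$. By the closed graph theorem, for a bounded interval $I$ the operator $\chi_B\chi_I(\HH_V)$ is bounded from $L^2$ to $L^\infty(B)$. It is therefore Hilbert-Schmidt. By (A2), the part of $M(z)$ coming from the spectrum in $I$ has boundary values almost everywhere. The remaining part is analytic across the interior of $I$, and it is compact by Rellich's theorem. This proves all the claims except $\IM M\neq 0$.

The Cayley transform $U$ of $\HH_V$ is an odd symmetric unitary completion of $Z_V\oplus Z_0$. Let $e,\Ee_\pm$ and $e',\Ee'_\pm$ be the objects of Proposition~\ref{prop-Wold}(ii) for the two summands. The unitary $U$ maps the span of $e,e'$ onto the span of $\Theta e,\Theta e'$, and $(\Theta e')^*Ue'=0$ by \eqref{eq-Kramers}. Hence $Ue'$ is a multiple of $\Theta e$. Therefore $\Ee_+\oplus\Ee'_-$ reduces $U$. On this space $U$ is the bilateral shift, and $\Ee_+$ corresponds to the Hardy space.

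The vector $\Theta e$ solves $(D+V+\imath)\Theta e=0$ on $\RM^2\setminus\{0\}$. By (A5), $g=\chi_B\Theta e$ is not zero, and so $g^*\Theta e\neq 0$. The projection of $g$ on $\Ee_+\oplus\Ee'_-$ is thus a non-zero element of the Hardy space, and it is non-zero almost everywhere on $\SM^1$. The spectral measure of $g$ therefore has an almost everywhere positive density. By (A4), $g^*(\IM M)g>0$ for almost every $E$.
\qed

The next lemma shows that, for typical values of the coefficients on the small squares, no constant shift of the potential on $B$ creates a bound state at a given energy.

\begin{lemma}
\label{lem-golden}
Let $E$ and $M$ be as in Lemma~\ref{lem-M}. For almost every $(\omega_q)_{q\subsetneq B}$, the operator $\one+MW$ with $W=t+\sum_{q\subsetneq B}\omega_q\chi_q$ is invertible for all $t\in\RM$.
\end{lemma}

\Proof For a bounded real function $W$ on $B$ let $\Nn_W=\Ker(\one+MW)$. This space is finite dimensional, and it is trivial exactly when $\one+MW$ is invertible. For $\phi\in\Nn_W$ the number $(W\phi)^*MW\phi=-\phi^*W\phi$ is real. As $\IM M\geq 0$, this gives
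\begin{equation}
\label{eq-nonrad}
(\IM M)\,W\phi\;=\;0\;.
\end{equation}
The same holds with $M^*$ in place of $M$, so $\Nn_W=\Ker(\one+M^*W)$. In particular, $\Nn_W$ is $\Theta$-invariant.

Call a parameter $(t,\omega)$ {\em $q$-isolated} if $\Nn_W\neq\{0\}$ and the parameter is isolated, within its $(t,\omega_q)$-plane, among the parameters with the same value of $\dim\Nn_W$. Each such plane contains only countably many $q$-isolated points. Moreover, these points form a Borel set, so its projection along $t$ is measurable. By Fubini's theorem, for almost every $\omega$ there is no $t$ and no $q$ such that $(t,\omega)$ is $q$-isolated. Fix such an $\omega$, and suppose that $\Nn_W\neq\{0\}$ for some $t$.

Let $\Psi\in\Ran(\IM M)$. By \eqref{eq-nonrad}, $\Psi$ is orthogonal to $W\Nn_W=\Ker(\one+WM)$. By the Fredholm alternative there is a vector $\Phi\perp\Nn_W$ with
$$
(\one+M^*W)\,\Phi\;=\;\Psi\;.
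$$
Fix $q\subsetneq B$. As the parameter is not $q$-isolated, there are
$$
W_n\;=\;W+\epsilon_n(a_n+b_n\chi_q)\;,\qquad 0<\epsilon_n\to 0\;,\quad a_n^2+b_n^2=1\;,
$$
with $\dim\Nn_{W_n}=\dim\Nn_W$. Passing to a subsequence, $(a_n,b_n)\to(a,b)$. The operators $\one+MW_n$ converge in norm to the Fredholm operator $\one+MW$, and the kernels have equal dimension. Hence every $\phi\in\Nn_W$ is a limit of vectors $\phi_n\in\Nn_{W_n}$. Using \eqref{eq-nonrad} for $W_n$, one finds
$$
0\;=\;\Psi^*W_n\phi_n\;=\;\Phi^*(\one+WM)W_n\phi_n\;=\;\Phi^*(W_n-W)\phi_n\;.
$$
Dividing by $\epsilon_n$ and taking the limit gives $\Phi^*(a+b\chi_q)\phi=0$. The same calculation applies to the pair $(\phi,0)$ in place of $(\Phi,\Psi)$ and gives $\phi^*(a+b\chi_q)\phi=0$. Therefore $b\neq 0$. Since $\Phi\perp\phi$, it follows that $\Phi^*\chi_q\phi=0$.

This holds for every dyadic square $q\subsetneq B$. Hence $\Phi(x)^*\phi(x)=0$ for almost every $x\in B$, for each $\phi\in\Nn_W$. Now a non-zero $\phi\in\Nn_W$ solves $(D+V+W-E)\phi=0$ in $B$, so its zeros are isolated by (A5). Away from them, $\phi(x)$ and $(\Theta\phi)(x)$ span $\CM^2$, and $\Theta\phi$ also lies in $\Nn_W$. Thus $\Phi=0$ and $\Psi=0$. This contradicts $\IM M\neq 0$.
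\qed

\noindent{\bf Proof of Theorem~\ref{theo-DiracRandom}.} Fix $B$ as above and condition on all $\omega_q$ with $q\not\subset B$. Write $V_\omega=V+W$ with $W=\sum_{q\subset B}\omega_q\chi_q$, so that $t=\omega_B$. The resolvent identity gives
$$
\chi_B(\HH_{V_\omega}-z)^{-1}\chi_B\;=\;(\one+M(z)W)^{-1}M(z)\;.
$$
By Lemmas~\ref{lem-M} and \ref{lem-golden} and Fubini's theorem, for almost every $(\omega_q)_{q\subsetneq B}$ there is a Lebesgue null set $N\subset\RM$, {\em independent of $\omega_B$}, outside of which the right hand side has a finite boundary value.

Let $g\in L^2(B,\CM^2)$. By (A4), the singular part of the spectral measure of $g$ is carried by $N$. By (A3), this spectral measure gives no weight to $N$ for almost every $\omega_B$. Taking countably many $B$ and $g$, one concludes that almost surely the whole first copy of $L^2(\RM^2,\CM^2)$ lies in the absolutely continuous subspace of $\HH_{V_\omega}$.

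Finally, decompose $Z_{V_\omega}$ by Proposition~\ref{prop-Wold}(ii). The space $\Ee_0$ reduces $\HH_{V_\omega}$ as well as every self-adjoint extension of $A_{V_\omega}$, and all these operators coincide on it. So each extension is absolutely continuous on $\Ee_0$. On $\Ee_+\oplus\Ee_-$ it is equivalent to $\Lambda_\RM$.
\qed

\section{Surfaces of three-dimensional insulators}
\label{sec-lattice}

\subsection{Definitions and locality estimates}

From now on $\Theta$ acts on $\ell^2(\ZM^3,\CM^{2L})$ by a fixed antiunitary of $\CM^{2L}$ with $\Theta^2=-\one$. The inclusion of the fiber at $y$ is $\delta_y$, and $A(x,y)=\delta_x^*A\delta_y$. An operator has range $r$ if $A(x,y)=0$ for $|x-y|>r$. Let $\ZM^3_+=\{x\in\ZM^3\,|\,x_3\geq 0\}$. The following data are fixed.

\begin{itemize}
\item A bounded self-adjoint operator $H$ of range $r$ on $\ell^2(\ZM^3,\CM^{2L})$ commuting with $\Theta$, and a bounded open interval $\Delta$ disjoint from its spectrum.
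\item A bounded self-adjoint operator $\Hh$ of range $r$ on $\ell^2(\ZM^3_+,\CM^{2L})$ commuting with $\Theta$, and a depth $w$ such that $\Hh(x,y)=H(x,y)$ whenever $x_3,y_3\geq w$.
\end{itemize}

Let $P$ be the spectral projection of $H$ below $\Delta$. Set $\xh=x/|x|$, with $\xh=e_3=(0,0,1)$ for $x=0$. The strong index \cite{GS,KK} is
$$
\nu(H)\;=\;\dim\Ker\bigl(P\,(\sigma\cdot\xh)\,P\big|_{\Ran P\otimes\CM^2}\bigr)\mod 2\;.
$$
By (A6) and the first step of the proof of Proposition~\ref{prop-BBC}, it is constant along norm continuous paths of such $H$ with the gap open.

Fix a smooth function $f$ which equals $1$ to the left of $\Delta$, equals $0$ to the right of $\Delta$, and has $f'<0$ on $\Delta$. Then $f(H)=P$. The map $E\mapsto e^{2\pi\imath f(E)}$ is a diffeomorphism from $\Delta$ onto $\SM^1\setminus\{1\}$, and it equals $1$ outside $\Delta$.

Two simple compactness facts will be used for continuous functions $u$. First, $u(H)$ and $u(\Hh)$ commute with continuous functions of $\xh$ modulo compact operators. Second, if $b$ is a bounded function on $\ZM^3_+$ which tends to $0$ at infinity within each slab $\{x_3\leq n\}$, then
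\begin{equation}
\label{eq-star}
u(\Hh)\,b\;\equiv\;u(H)\,b\;.
\end{equation}
For polynomials $u$ both facts are clear, because the operators to be shown compact have finite range and matrix elements tending to zero. They extend to continuous $u$ by norm approximation. Trace class estimates will come from the criterion $\sum_y\|A\delta_y\|<\infty$ and the next lemma.

\begin{lemma}
\label{lem-local}
Let $H_1,H_2$ be self-adjoint operators of range $r$ over subsets $\Omega_1,\Omega_2$ of $\ZM^3$. Let $u$ be smooth, and let $B$ be the ball of radius $n\geq 1$ around $y\in\Omega_1$. For each $N$ there is a constant $C$, depending only on $u,N,r,L$ and bounds for the norms of the operators, such that the following hold.

\vspace{.1cm}

\noindent {\rm (i)} $\|(\one-\chi_B)u(H_1)\delta_y\|\leq Cn^{-N}$.

\vspace{.1cm}

\noindent {\rm (ii)} If $H_1$ and $H_2$ have the same sites and matrix elements in $B$, then $\|(u(H_1)-u(H_2))\delta_y\|\leq Cn^{-N}$.

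\vspace{.1cm}

\noindent {\rm (iii)} Suppose that $u$ vanishes outside $\Delta$, that $B\cap\ZM^3\subset\Omega_1$, and that $\|H_1(x,x')-H(x,x')\|\leq c/n$ for $x,x'\in B$. Then $\|u(H_1)\delta_y\|\leq Cn^{-N}$, where $C$ also depends on $c$.
\end{lemma}

\Proof By Jackson's theorem, on a fixed compact interval $u$ is within $Cn^{-N}$ of a polynomial $p$ of degree at most $n/r$. The range of $p(H_1)\delta_y$ is supported in $B$ and depends only on the matrix elements in $B$. This gives (i) and (ii). For (iii) apply (ii) with $H_2=H+\chi_B(H_1-H)\chi_B$. The spectrum of $H_2$ lies within $O(n^{-1})$ of $\RM\setminus\Delta$, where $u$ vanishes to all orders. Hence $\|u(H_2)\|\leq Cn^{-N}$.
\qed

\subsection{The strong index as a surface index}

Introduce polar coordinates around a vertical axis which avoids the lattice:
$$
x_1+\imath x_2-\tfrac{1+\imath}{2}\;=\;\varrho(x)\,F(x)\;,\qquad\varrho(x)>0\;,\quad|F(x)|=1\;.
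$$
The multiplication operator $F$ is odd symmetric. Set $\rho=f(\Hh)$ and $\Uh=e^{2\pi\imath\rho}$. By \eqref{eq-star},
\begin{equation}
\label{eq-F}
u(\Hh)\,F\;\equiv\;u(\Hh)\,(\xh_1+\imath\xh_2)\;\equiv\;F\,u(\Hh)
\qquad\mbox{if }u\mbox{ vanishes outside }\Delta\;.
\end{equation}
In particular $\Uh F\equiv F\Uh$. Hence $\Uh F+F\Uh$ is an odd symmetric Fredholm operator.

\begin{proposi}
\label{prop-BBC}
One has $\dim\Ker(\Uh F+F\Uh)=\nu(H)$ {\rm mod} $2$.
\end{proposi}

\Proof {\em Step 1: an index for symbols.} Let $\Cc$ be the tensor product of $\Theta$ with the antiunitary $v\mapsto\imath\sigma_2\overline{v}$ of $\CM^2$. If $Y_1,Y_2,Y_3$ are self-adjoint and commute with $\Theta$, then $\sigma\cdot Y=\sum_jY_j\otimes\sigma_j$ anticommutes with $\Cc$. Whenever it is Fredholm, the parity of the dimension of its kernel is a homotopy invariant by (A6).

In the Calkin algebra of the half-space, $\rho,\xh_1,\xh_2,\xh_3$ commute, and $\rho(\one-\rho)\xh_3\equiv 0$ by \eqref{eq-star}. Their joint spectrum therefore lies in
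$$
\Sigma\;=\;\bigl\{(t,\xi)\in[0,1]\times\SM^2\;\big|\;\xi_3\geq 0\,,\;\;t(1-t)\,\xi_3=0\bigr\}\;.
$$
This is a cylinder with two caps, hence a two-sphere. For a continuous map $v:\Sigma\to\SM^2$, functional calculus defines elements $v_j(\rho,\xh)$ of the Calkin algebra. They are self-adjoint and fixed under conjugation by $\Theta$. Choose lifts $Y_j$ with the same two properties. Then $(\sigma\cdot Y)^2\equiv\one$. Let $\nu(v)$ be the parity of $\dim\Ker(\sigma\cdot Y)$.

This number does not depend on the lifts. It is locally constant in $v$, since nearby symbols have nearby lifts, and $\nu(-v)=\nu(v)$. The antipodal map of $\SM^2$ has degree $-1$. By Hopf's theorem, $\nu(v)$ thus has the same value for all maps $v$ of degree $\pm 1$.

{\em Step 2: this value is $\nu(H)$.} For continuous $n:\SM^2\to\SM^2$ consider, over $\ZM^3$, the operator
$$
Y_n\;=\;P\,\bigl(\sigma\cdot n(\xh)\bigr)P\,+\,(\one-P)\,\sigma_3\;.
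$$
It is self-adjoint, anticommutes with $\Cc$ and satisfies $Y_n^2\equiv\one$. If $n$ is the identity, the parity of its kernel is $\nu(H)$. Deform $n$ to a map of degree one which equals $e_3$ on the closed lower hemisphere. Then by \eqref{eq-star}
$$
Y_n\;\equiv\;\sigma_3+P\,\sigma\cdot(n(\xh)-e_3)\;\equiv\;\sigma_3+\rho\,\sigma\cdot(n(\xh)-e_3)\;.
$$
The right hand side is $\sigma_3$ on the lower half-space. On the upper one it has the symbol $v_0(t,\xi)=e_3+t(n(\xi)-e_3)$. This symbol equals $n$ on the cap $t=1$ and is constant on the rest of $\Sigma$. It has degree $\pm 1$, and $\nu(v_0)=\nu(H)$.

{\em Step 3: a second symbol.} The map
$$
v_1(t,\xi)\;=\;\bigl(\xi_1\sin\pi t\,,\;\xi_2\sin\pi t\,,\;\cos\pi t\bigr)
$$
collapses the two caps to the poles and is given by spherical coordinates on the cylinder. Its degree is $\pm1$, so $\nu(v_1)=\nu(H)$. For small $\epsilon\geq 0$, let $c$ and $s$ be the cosine and sine of $\epsilon+(\pi-2\epsilon)\rho$, and set
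$$
Y_\epsilon\;=\;\begin{pmatrix}c & s^{\frac12}F^*s^{\frac12}\\ s^{\frac12}Fs^{\frac12} & -c\end{pmatrix}\;,
\qquad
T_\epsilon\;=\;cFc+sFs\;.
$$
Both depend norm continuously on $\epsilon$. The operator $Y_\epsilon$ is self-adjoint and anticommutes with $\Cc$, and $T_\epsilon$ is odd symmetric. By \eqref{eq-F}, $Y_0$ is a lift for the symbol $v_1$. Moreover,
$$
\Uh F+F\Uh\;=\;2\,e^{\imath\pi\rho}\,T_0\,e^{\imath\pi\rho}\;.
$$
By (A6), it remains to show that $Y_\epsilon$ and $T_\epsilon$ have kernels of equal dimension for small $\epsilon>0$. Then $s$ is invertible. With $h=cs^{-1}$,
$$
Y_\epsilon\;=\;s^{\frac12}\begin{pmatrix}h & F^*\\ F & -h\end{pmatrix}s^{\frac12}\;,
\qquad
T_\epsilon\;=\;s\,(F+hFh)\,s\;.
$$
A vector $\binom{\phi}{\psi}$ lies in the kernel of the middle matrix if and only if $\psi=-Fh\phi$ and $(F+hFh)\phi=0$. This completes the proof.
\qed

\subsection{Absolutely continuous spectrum}

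Choose angles $\theta(x,y)=-\theta(y,x)\in[-\pi,\pi]$ with $F(x)=e^{\imath\theta(x,y)}F(y)$. For $|x-y|\leq r$ one has $|\theta(x,y)|\leq C/\varrho(x)$. A thin tube of flux $\pi$ along the axis is described by
$$
H_\pi(x,y)\;=\;e^{\frac{\imath}{2}\theta(x,y)}\,\Hh(x,y)\;.
$$
This operator commutes with the antiunitary $\Theta_\pi=F\Theta$, and $\Theta_\pi^2=-\one$.

The tube is itself a conducting channel. To be left with the surface alone, let the flux spread out. Fix a function $\eta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The {\em vortex Hamiltonian} is
$$
H_v(x,y)\;=\;\exp\Bigl(\frac{\imath}{2}\,\eta\Bigl(\frac{x_3+y_3}{\varrho(x)+\varrho(y)}\Bigr)\theta(x,y)\Bigr)\,\Hh(x,y)\;.
$$
Its magnetic field is confined to a cone pointing into the bulk. One has $\|H_v(x,y)-\Hh(x,y)\|\leq C(1+|x|)^{-1}$, so $H_v\equiv\Hh$.

\begin{defini}
Let $0<\alpha\leq 1$ and $\Omega_\alpha=\{x\in\ZM^3_+\,|\,x_3\leq\varrho(x)^\alpha\}$. A flux operator is a bounded self-adjoint operator $\HF$ of range $r$ over a set $\Omega$ with $\Omega_\alpha\subset\Omega\subset\ZM^3_+$, such that $\HF(x,y)=H_\pi(x,y)$ for all $x,y\in\Omega_\alpha$.
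\end{defini}

Nothing else is required outside $\Omega_\alpha$. Both $H_\pi$ and $H_v$ are flux operators with $\alpha=1$. For any $\alpha$, the restriction of $H_\pi$ to the film $\Omega_\alpha$ is a flux operator.

\begin{theo}
\label{theo-vortex}
{\rm (i)} The absolutely continuous part of $H_v$ in $\Delta$ is unitarily equivalent to
$$
\Lambda_\Delta^{\oplus\nu(H)}\oplus K\oplus K
$$
for some self-adjoint $K$. Hence, at almost every energy in $\Delta$, its multiplicity is infinite or equal to $\nu(H)$ modulo $2$.

\vspace{.1cm}

\noindent {\rm (ii)} If $\nu(H)=1$, every flux operator has a direct summand equivalent to $\Lambda_\Delta$.
\end{theo}

\Proof Let $\HF$ be a flux operator, and set $U=e^{2\pi\imath f(\HF)}$ and $U_\pi=e^{2\pi\imath f(H_\pi)}$. Write $d(x)=\varrho(x)^\alpha$, and let $Q$ be the projection on the sites with $0\leq x_3\leq d(x)/2$.

{\em Step 1: decoupling.} Let $y$ be such a site with $|y|$ large, and let $B$ be the ball of radius $d(y)/8$ around $y$. On $B$ the function $d$ is $1$-Lipschitz, so $d\geq\frac78d(y)$ there. Hence $B\cap\ZM^3_+\subset\Omega_\alpha$, and Lemma~\ref{lem-local}(ii) gives
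$$
\|(U-U_\pi)\delta_y\|\;\leq\;C\,d(y)^{-N}\;.
$$
The same bound holds for $\|(\one-Q)U\delta_y\|$. Indeed, if $y_3\leq d(y)/4$, then all sites of $B\cap\ZM^3_+$ belong to $Q$, and Lemma~\ref{lem-local}(i) applies. If $y_3>d(y)/4$, then $B$ lies at depth at least $w$, and the matrix elements of $\HF-H$ in $B$ are $O(1/\varrho(y))$. In this case Lemma~\ref{lem-local}(iii) bounds $(U-\one)\delta_y$, while $(\one-Q)\delta_y=0$. The same estimates hold for $U^*$.

For large $N$, these bounds are summable over the sites of $Q$. Therefore, up to trace class operators,
\begin{equation}
\label{eq-decouple}
U\;=\;T\oplus T'\;,\qquad T=QU_\pi Q\;,\quad T'=(\one-Q)U(\one-Q)\;,
\end{equation}
and both $T$ and $T'$ are unitary on their respective spaces up to trace class errors. The operator $T$ is odd symmetric with respect to $\Theta_\pi$.

{\em Step 2: the parity of $\Ker T$.} On the half-space let $\widetilde{T}=T+(\one-Q)$. Its odd symmetry with respect to $\Theta_\pi$ reads $F\widetilde{T}^\tau F^*=\widetilde{T}$, where $\tau$ refers to $\Theta$. Thus
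$$
(\widetilde{T}F)^\tau\;=\;F\,\widetilde{T}^\tau\;=\;\widetilde{T}F\;.
$$
The matrix elements of $H_\pi-\Hh$ tend to zero as $\varrho\to\infty$. Polynomial approximation therefore gives $U_\pi Q\equiv\Uh Q$. Furthermore $(\Uh-\one)(\one-Q)\equiv 0$ by \eqref{eq-star}, and likewise for $\Uh^*$. Hence $\widetilde{T}\equiv\Uh$ and
$$
\widetilde{T}F\;\equiv\;\tfrac12\,(\Uh F+F\Uh)\;.
$$
Both sides are Fredholm and odd symmetric with respect to $\Theta$. By (A6) and Proposition~\ref{prop-BBC}, $\dim\Ker T=\nu(H)$ mod $2$.

{\em Step 3: conclusion.} By Corollary~\ref{coro-trace}, $T$ is a trace class perturbation of a unitary equivalent to $S^{\oplus\nu(H)}\oplus R\oplus R$. By \eqref{eq-decouple}, $T'$ has Fredholm index zero, so it is a trace class perturbation of a unitary $U'$. By (A1), $U$ and $S^{\oplus\nu(H)}\oplus R\oplus R\oplus U'$ have equivalent absolutely continuous parts. Inverting the diffeomorphism $e^{2\pi\imath f}$ on $\Delta$ proves (ii).

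For $\HF=H_v$, apply Lemma~\ref{lem-local}(iii) with $n=y_3/2$. For smooth $u$ vanishing outside $\Delta$, this gives
\begin{equation}
\label{eq-depth}
\|u(H_v)\delta_y\|\;\leq\;C_N\,(1+y_3)^{-N}\;,\qquad y\in\ZM^3_+\;.
\end{equation}
With $\alpha=1$, the sites outside $Q$ satisfy $y_3\geq c|y|$. Hence $T'-\one$ is of trace class, and one can take $U'=\one$. This proves (i).
\qed

\noindent{\bf Remark} Without the vortex, $\Hh$ commutes with $\Theta$. Its multiplicity is then even or infinite, whatever $\nu(H)$ is. The vortex is what makes the index visible in the multiplicity.
\hfill$\diamond$

\begin{coro}
\label{coro-escape}
Let $\nu(H)=1$. For every compact interval $I\subset\Delta$ of positive length, there is a unit vector $\psi$ with $H_v$-spectral support in $I$ such that $\psi_t=e^{-\imath tH_v}\psi$ satisfies
$$
\lim_{n\to\infty}\;\sup_{t\in\RM}\;\|\chi_{\{x_3\geq n\}}\psi_t\|\;=\;0\;,
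\qquad
\int_\RM dt\;\|\chi_{\{|x|\leq\ell\}}\psi_t\|^2\;\leq\;C\,\ell^2\quad(\ell\geq 1)\;.
$$
Thus $\psi_t$ stays at the surface and escapes along it at least diffusively.
\end{coro}

\Proof Take $\psi=|I|^{-\frac12}\chi_I$ in the summand $\Lambda_\Delta$. Choose a smooth real $u$ which equals $1$ on $I$ and vanishes outside $\Delta$, so that $\psi_t=u(H_v)\psi_t$. Polynomial approximation and $u(H)=0$ show that $\|\chi_{\{x_3\geq n\}}u(\Hh)\|\to 0$. As $u(H_v)\equiv u(\Hh)$, the first claim follows. By Plancherel's theorem, $\int dt\,|\phi^*\psi_t|^2\leq 2\pi|I|^{-1}\|\phi\|^2$ for every $\phi$. Sum this over the columns $\phi$ of $u(H_v)\delta_y$ with $|y|\leq\ell$, and use \eqref{eq-depth}.
\qed

\subsection{Random films}

Decompose $\CM^{2L}$ into $L$ orthogonal $\Theta$-invariant planes. Let $p_j$, with $j=(x,l)$, be the rank two projection on the $l$-th plane at the site $x$. Let $\HF$ be a flux operator commuting with $\Theta_\pi$, for instance the restriction of $H_\pi$ to $\Omega_\alpha$. Suppose that the graph in which $j\neq k$ are joined when $p_k\HF p_j\neq 0$ is connected. Set
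$$
\HF_\omega\;=\;\HF+\sum_j\omega_j\,p_j\;.
$$
Here the $\omega_j$ are independent and uniformly bounded, with absolutely continuous distributions, and $|\omega_j|\leq\delta$ at all sites with $x_3\geq w$. Let $\Delta_\delta$ be the interval $\Delta$ shortened by $\delta$ at both ends, and suppose that it is not empty.

\begin{theo}
\label{theo-film}
If $\nu(H)=1$, then almost surely the spectrum of $\HF_\omega$ covers $\Delta_\delta$ and is purely absolutely continuous there.
\end{theo}

\Proof Absorb the potential into $\Hh$, and absorb its part at depth $x_3\geq w$ into $H$ as well. The new bulk operator has the gap $\Delta_\delta$, and its index is $1$ by homotopy invariance. So Theorem~\ref{theo-vortex}(ii) applies for every $\omega$.

Let $G(z)=(\HF_\omega-z)^{-1}$. An odd symmetric operator on a two-dimensional space is a scalar. Hence $p_jG(z)p_j=m_j(z)p_j$, where $m_j$ is the Borel transform of a probability measure $\mu_j$. Let $\Sigma_j$ be the set of $E$ for which $m_j(E+\imath 0)$ exists, is finite and has positive imaginary part. Shifting $\omega_j$ by $t$ replaces $m_j$ by $m_j/(1+tm_j)$, so $\Sigma_j$ does not depend on $\omega_j$. By Theorem~\ref{theo-vortex}(ii) and (A4), the $\Sigma_j$ together cover almost all of $\Delta_\delta$.

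Let $j$ and $k$ be joined, and set $g=p_kGp_j$. Then $g(z)=-z^{-2}p_k\HF p_j+O(z^{-3})$ does not vanish identically. By (A4), $g(E+\imath 0)$ is finite and non-zero for almost every $E$. Consider such an $E\in\Sigma_k$, and suppose that $m_j(E+\imath 0)$ is real. The operator with $\omega_k$ shifted by $t\neq 0$ has a resolvent $G^t$ satisfying
$$
G^tp_j\;=\;Gp_j\,-\,\frac{t}{1+tm_k}\;Gp_k\,g\;.
$$
At $z=E+\imath\epsilon$ one has $\epsilon\,(Gp_i)^*Gp_i=(\IM m_i)\,p_i$ for every $i$. Multiplying by $\epsilon^{\frac12}$ and letting $\epsilon\to 0$ therefore gives
$$
\IM m_j^t(E+\imath 0)\;=\;\frac{t^2\,\IM m_k}{|1+tm_k|^2}\;\|g\|^2\;>\;0\;.
$$
Thus, with $E$ and the other variables fixed, the situation just considered occurs for at most one value of $\omega_k$. By Fubini's theorem, $\Sigma_k\setminus\Sigma_j$ is almost surely a null set. As the graph is connected, $\Delta_\delta\setminus\Sigma_j$ is almost surely a null set for every $j$.

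This set does not depend on $\omega_j$. By (A3), it almost surely has $\mu_j$-measure zero. By (A4), the singular part of $\mu_j$ gives no weight to $\Sigma_j$. Hence all $\mu_j$ are absolutely continuous on $\Delta_\delta$. Since $\sum_jp_j=\one$, the claim follows.
\qed

\section{Example}
\label{sec-example}

Let $\tau_j$ be a second set of Pauli matrices. On $\CM^4$ consider the Wilson-Dirac Hamiltonian
$$
H(k)\;=\;\sum_{j=1}^3\sin(k_j)\,\tau_1\otimes\sigma_j\;+\;\mu(k)\,\tau_3\otimes\one\;,
\qquad
\mu(k)=2-\sum_{j=1}^3\cos(k_j)\;,
$$
with $\Theta$ given by $\one\otimes\imath\sigma_2$ composed with complex conjugation. The scalar $H(k)^2$ is affine in each $\cos(k_j)$, and it is at least $1$ when all cosines are $\pm 1$. Hence $\Delta=(-1,1)$ is a gap.

To calculate the index, note that $H$ anticommutes with $\tau_2\otimes\one$. In this grading $\one-2P=\binom{0\;\;u^*}{u\;\;0}$. Up to constant unitary factors, $u(k)\in{\rm SU}(2)=\SM^3$ is the direction of the vector $(\sin k_1,\sin k_2,\sin k_3,\mu(k))$. The point $(0,0,0,-1)$ has the single, regular preimage $k=0$, so $u$ has degree $\pm 1$.

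Let $\Pi=\frac12(\one+\sigma\cdot\xh)$ and $\Pi'=u^*\Pi u$. The operator in the definition of $\nu(H)$ is unitarily equivalent to $\Pi+\Pi'-\one$. Its kernel is
$$
(\Ran\Pi\cap\Ker\Pi')\;\oplus\;(\Ker\Pi\cap\Ran\Pi')\;.
$$
The difference of the dimensions of the two summands is the index of the pair $\Pi,\Pi'$. Up to a sign, this equals the degree of $u$ by the odd index theorem \cite[Chapter 6]{PS}. Thus $\nu(H)=1$.

Theorem~\ref{theo-vortex} therefore applies to this model with any bounded time-reversal invariant finite range perturbation in finitely many surface layers. For Theorem~\ref{theo-film}, take as planes the two eigenspaces of $\tau_3$; the resulting graph on $\Omega_\alpha$ is connected. One obtains an Anderson-type model on a film with volume growth $\ell^{2+\alpha}$, for any $\alpha\in(0,1]$. Its potential is independent from site to site, of size $\delta<1$ in the interior and of arbitrary size at the flat surface. Its spectrum in $(-1+\delta,1-\delta)$ is almost surely purely absolutely continuous.

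\appendix

\section{Reminders from spectral theory}

\noindent{\bf (A1)} Two unitaries whose difference is of trace class have unitarily equivalent absolutely continuous parts (Birman and Krein; see \cite[Chapter 6]{Yaf}).

\vspace{.2cm}

\noindent{\bf (A2)} If $A$ is self-adjoint and $\Gamma$ is Hilbert-Schmidt, then $\Gamma(A-E-\imath\epsilon)^{-1}\Gamma^*$ converges in Hilbert-Schmidt norm as $\epsilon\downarrow 0$, for almost every $E$ (Birman and Entina; see \cite[Section 6.1]{Yaf}).

\vspace{.2cm}

\noindent{\bf (A3)} If $A$ is self-adjoint, $p$ is an orthogonal projection, $g=pg$, and $N\subset\RM$ is a Borel set, then $\int_\RM dt\,\|\chi_N(A+tp)g\|^2\leq|N|\,\|g\|^2$ (spectral averaging \cite{SW,CH}).

\vspace{.2cm}

\noindent{\bf (A4)} Let $m$ be the Borel transform of a finite positive measure on $\RM$. The density of the absolutely continuous part is $\pi^{-1}\IM m(E+\imath 0)$. The singular part is carried by the set where $\IM m(E+\imath\epsilon)\to\infty$. A matrix element of a resolvent has finite boundary values almost everywhere, and these are non-zero almost everywhere unless it vanishes identically in the upper half-plane \cite[Chapter 1]{Yaf}.

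\vspace{.2cm}

\noindent{\bf (A5)} Let $V$ be bounded and $z\in\CM$. A non-zero locally square integrable solution of $(D+V-z)\phi=0$ on a connected open subset of $\RM^2\setminus\{0\}$ has only isolated zeros. Indeed, $\phi$ is locally in $W^{1,4}$, and $\Phi=(\phi_1,\overline{\phi_2})$ satisfies $\overline{\partial}\Phi=C\Phi$ with a locally bounded real-linear $C$. Hence the Carleman similarity principle \cite[Section 2]{FHS} applies.

\vspace{.2cm}

\noindent{\bf (A6)} The parity of $\dim\Ker T$ is locally constant, and invariant under compact perturbations, within each of two classes of Fredholm operators \cite{AtS,SB2}. The first consists of the self-adjoint operators anticommuting with a fixed antiunitary; their non-zero eigenvalues come in pairs $\pm\lambda$. The second consists of the odd symmetric operators; for these the non-zero eigenvalues of $T^*T$ have even multiplicity, because $(\Theta T)^2=-T^*T$.

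\end{document}
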